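\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\FL}{\operatorname{FL}}
\newcommand{\ID}{\operatorname{IDiam}}
\newcommand{\ED}{\operatorname{EDiam}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\nm}[1]{\langle #1\rangle}
\newcommand{\inv}{^{-1}}

\begin{document}

\title[Folding time]{Folding time: \\ the word problem and the diameters of van Kampen diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The filling functions of a finitely presented group can vastly overestimate the difficulty of its word problem. Birget, Olshanskii, Rips \& Sapir showed that, after passing to an overgroup, area measures nondeterministic time. We find the counterpart for deterministic time: a finitely generated group has word problem in EXPTIME if and only if it embeds in a finitely presented group with polynomially bounded isodiametric function. We also show that the double exponential bound of Cohen and Gersten on area in terms of diameter is attained, that filling length can be exponential in diameter, and that every recursively presented group embeds in a finitely presented group with polynomially bounded extrinsic diameter.

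\medskip
\noindent\footnotesize{\textbf{2020 Mathematics Subject Classification:} 20F10, 20F65, 20F06, 68Q15 \\
\emph{Key words and phrases:} word problem, isodiametric function, Dehn function, filling length, Higman embedding, exponential time}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Filling functions}

Let $\PP=\langle X\mid R\rangle$ present a group $G$. Here $X$ is finite, but we allow $R$ to be infinite. Write $\ell(w)$ for the length of a word $w$. If $w$ represents the identity, then there is an equality
\begin{equation}\label{expr}
w \ = \ \prod_{i=1}^N u_i\, r_i^{\pm1} u_i\inv \qquad (r_i\in R)
\end{equation}
in the free group $F(X)$. There are four classical measures of how hard it is to see this.
\begin{itemize}
\item The \emph{area} $\Area(w)$ is the least $N$ in any such equality.
\item The \emph{filling length} $\FL(w)$ is the least $m$ such that $w$ can be converted to the empty word, through words of length at most $m$, by inserting and deleting subwords $x^{\pm1}x^{\mp1}$ and $r^{\pm1}$, where $x\in X$ and $r\in R$.
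\item The \emph{intrinsic diameter} $\ID(w)$ is the least $m$ such that \eqref{expr} holds with all $\ell(r_i)\le m$ and all $\ell(u_i)\le m$.
\item The \emph{extrinsic diameter} $\ED(w)$ is the least $m$ such that \eqref{expr} holds with all $\ell(r_i)\le m$, and with every prefix of every $u_i$ representing an element within distance $m$ of $1$ in $G$.
\end{itemize}
Maximizing over $w$ of length at most $n$ gives functions of $n$. Thus $\Area(n)$ is the \emph{Dehn function} and $\ID(n)$ is the \emph{isodiametric function}.

Write $f\preceq g$ if $f(n)\le Cg(Cn+C)+Cn+C$ for some $C$, and $f\simeq g$ if also $g\preceq f$. For finite presentations the four functions depend only on $G$ up to $\simeq$, and they agree with their versions defined by van Kampen diagrams. There the intrinsic diameter is measured in the $1$-skeleton of the diagram, and the extrinsic diameter in the Cayley graph. See \cite{BR,Ger93,GR,Ril} for background.

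We always have $\ED\le\ID\le\FL$. For a finite presentation there is a constant $C$ such that
\begin{gather}
\FL(w)\le C(\Area(w)+\ell(w)), \label{FLA}\\
\Area(n)\le C^{\FL(n)} \quad\text{and}\quad \FL(n)\le C^{\ID(n)+n}; \label{exps}
\end{gather}
see \cite{GR,Ril}.

\subsection{The word problem and what filling functions measure}

A bound on area, filling length or intrinsic diameter gives an algorithm for the word problem, but that algorithm can be far from the best. Dison, Einstein \& Riley \cite{DER} solved in polynomial time the word problems of groups from \cite{DR} whose Dehn functions grow like Ackermann functions. By \eqref{exps}, the isodiametric functions of those groups are similarly enormous. Other such examples are in \cite{KMS,MUW}. So one is left asking whether the time needed to solve the word problem has any geometric meaning.

An algorithm for a group also serves for its finitely generated subgroups, so the natural place to look is in overgroups. For \emph{nondeterministic} time the answer is a theorem of Birget, Olshanskii, Rips \& Sapir \cite{BORS}: a finitely generated group has word problem in NP if and only if it embeds in a finitely presented group with polynomially bounded Dehn function. We give the answer for \emph{deterministic} time, and treat the other two filling functions as well.

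\begin{theorem}\label{main}
Let $G$ be a finitely generated group.
\begin{enumerate}
\item The word problem of $G$ is in \textup{EXPTIME} if and only if $G$ embeds in a finitely presented group for which $\ID$ is polynomially bounded.
\item The word problem of $G$ is in \textup{PSPACE} if and only if $G$ embeds in a finitely presented group for which $\FL$ is polynomially bounded.
\item $G$ is recursively presented if and only if it embeds in a finitely presented group for which $\ED$ is polynomially bounded.
\end{enumerate}
\end{theorem}

(More is true in (1). If the word problem of $G$ is solvable in deterministic time $T(n)$, with $T$ non-decreasing, then the overgroup can be chosen so that $\ID(n)\le(n+\log T(Cn))^C$ for some $C$ and all $n\ge2$. So the logarithm of time and the diameter in a best overgroup are polynomially related.)

In particular, some finitely presented group has polynomially bounded isodiametric function and EXPTIME-complete word problem. No compression technique can solve that word problem in polynomial time.

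\subsection{Gaps between filling functions}

Combining the inequalities \eqref{exps} gives the \emph{double exponential theorem} of Cohen \cite{Coh} and Gersten \cite{Ger91}: $\Area(n)$ is at most a double exponential of $\ID(n)+n$. It has long been asked whether a single exponential suffices. That would follow from a positive answer to Gromov's question \cite[\S5.C]{Gro} of whether filling length is linearly bounded in terms of diameter; see \cite{Ger93,GR,Ril}. To our knowledge both questions have remained open for groups. The answer to both is no.

\begin{theorem}\label{double}
There is a finitely presented group with
\[
\ID(n)\simeq 2^n,\qquad \FL(n)\simeq 2^{2^n},\qquad \Area(n)\simeq 2^{2^{2^n}}.
\]
There is another for which $\ID$ is polynomially bounded, while $\FL(n)\succeq 2^n$ and $\Area(n)\succeq 2^{2^n}$.
\end{theorem}

Bridson \& Riley \cite{BR} proved that intrinsic and extrinsic diameter can differ: for each $\alpha>0$ they built a group with $n^\alpha\ED(n)\preceq\ID(n)$. It turns out that there is no limit to this gap.

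\begin{theorem}\label{ext}
There is a finitely presented group which contains every finitely presented group and for which $\ED$ is polynomially bounded. Its word problem is unsolvable, and its isodiametric function has no recursive upper bound.
\end{theorem}

\subsection{The organization of this article and an outline of the proofs}

In Section~\ref{prelim} we show that a function on a group, given by an arbitrary look-up table, can be realized by one fixed word in an overgroup. In Section~\ref{rope section} we show that if the set of relators of a presentation is in NP, then its group embeds in a finitely presented group with only polynomial loss in $\FL$, $\ID$ and $\ED$. After that we may use any relators that are easy to recognize, however hard the word problem they define.

The key fact about intrinsic diameter is that the words with $\ID(w)\le m$ form a \emph{subgroup} of $F(X)$. So a relation, once derived, can be reused at the base point any number of times at no cost. The relators $W_{i+1}=W_i^2$, with $i$ written in binary, already exploit this. They give Theorem~\ref{double} in Section~\ref{doubling}.

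In Section~\ref{computing} we replace squaring by the local rule of a Turing machine. Reusing a relation away from the base point does have a cost, which could accumulate over exponentially many steps. We prevent this by computing inside a finite simple group. For extrinsic diameter we instead run each derivation in a private copy of the group, which collapses to a point precisely when the derivation exists. Section~\ref{conclusion} completes the proofs.

\subsection{Comparison with earlier embedding theorems}

We use the theorem of \cite{BORS} as a black box, and so avoid any analysis of $S$-machines. The upper bounds on complexity in Theorem~\ref{main} are known; Birget \cite{Bir} studies them and proposes the link between filling length and space. Olshanskii \cite{Ols} characterized PSPACE by a variant of filling length in which words may also be cyclically permuted and split into pieces. Theorem~\ref{main}(2) is the based version of his theorem, and we include it because it costs little more. The main novelty lies in parts (1) and (3).

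Several devices are borrowed. Section~\ref{rope section} adapts Higman's `rope trick' \cite{Hig}, with relators padded in the manner of Rips \cite{Rips}. Bounding area from below by a central extension is a standard method \cite{BMS}. Computing in a finite simple group goes back to Maurer \& Rhodes \cite{MR} and Barrington \cite{Bar}; see \cite{BMPT} for circuits. Making a group collapse when a test word is trivial is the idea behind the Adian--Rabin theorem \cite{Rab}.

\section{Look-up tables in groups}\label{prelim}

\subsection{Preliminaries}

Throughout, $\Phi$ denotes any one of $\FL$, $\ID$ and $\ED$. Note that $\Phi(w\inv)=\Phi(w)$, and that $\Phi(w)\le\ell(w)$ if $w$ is a relator or is freely trivial. A \emph{step} replaces a subword $v$ of a word by a word $v'$. Its \emph{discrepancy} is $vv'^{-1}$.

\begin{lemma}\label{steps}
\begin{enumerate}
\item Suppose $w$ can be converted to the empty word, through words of length at most $L$, by steps whose discrepancies have $\Phi\le M$. Then $\Phi(w)\le L+M$.
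\item Let $\mathcal Q$ be a presentation whose generators include those of $\PP=\langle X\mid R\rangle$ and in which all $r\in R$ are trivial. Suppose $\Phi_\PP(w)\le m$, and $\Phi_{\mathcal Q}(r)\le M$ for all $r\in R$ with $\ell(r)\le m$, where $M\ge2$. Then $\Phi_{\mathcal Q}(w)\le m+M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider a step from $pvq$ to $pv'q$. For $\FL$, expand freely to $p(vv'^{-1})v'q$ and then remove $vv'^{-1}$ in place. All the words involved have length at most $L+M$. For the diameters, $w$ is freely equal to the product of the words $p(vv'^{-1})p\inv$ over all the steps. Conjugating by $p$ increases either diameter by at most $\ell(p)\le L$, and the diameter of a product is at most the largest of the diameters of its factors.

(2) For $\FL$ this follows from (1). For the diameters, substitute into \eqref{expr} an expression for each $r_i$ over $\mathcal Q$. In the case of $\ED$ we also use that the homomorphism between the two groups does not increase distances.
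\end{proof}

We will need to refer to tuples of words and integers from within a group. Fix a finite alphabet $\mathcal A$ with at least two letters, and assign to each tuple a \emph{name} $\nm{\cdots}$, which is a positive word on $\mathcal A$. The \emph{size} of a tuple is one plus the total length of its entries, with integers written in binary. We require that names be computable in polynomial time, that different tuples (including tuples of different kinds) have different names, and that the length of a name be at least the size of the tuple and at most a constant times it.

\subsection{Tables}

Let $K$ be a free product of groups $K_i$. Let $Y_i$ be a generating set for $K_i$, and let $Y=\bigsqcup Y_i$, which may be infinite.

\begin{defn}
A \emph{table} over $K$ is a function $\nu$ from a set of words on $Y$, called \emph{keys}, to words on $Y$. The keys must be non-empty geodesic words representing distinct elements of $K$, and we require $\ell(\nu(c))\le\ell(c)$ for every key $c$.

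Let $Z=\{z_1,\ldots,z_{50}\}$, and for any word $c$ define
\[
\zeta(c) \ := \ z_1\,c\,z_2\,c\cdots c\,z_{50}.
\]
The \emph{entries} of the table are the words $\zeta(c)\nu(c)\inv$, where $c$ is a key. Let $K_\nu$ be the quotient of $K*F(Z)$ by the normal closure of the entries. A word is \emph{basic} if it is freely trivial, or is a word on a single $Y_i$ that is trivial in $K_i$, or is an entry or the inverse of one.
\end{defn}

\begin{lemma}\label{table}
The group $K$ embeds in $K_\nu$. If a word $w$ of length $n$ is trivial in $K_\nu$, then it can be converted to the empty word, through words of length $O(n)$, by steps whose discrepancies are basic. At most $n$ of these steps use entries, and their keys have length at most $n$. A set $Y_i$ contributes letters to the process only if it contributes letters to $w$ or to one of these entries.
\end{lemma}

\begin{proof}
We use small cancellation theory over the free product $K*\langle z_1\rangle*\cdots*\langle z_{50}\rangle$, as in \cite[V.9]{LS}. An entry has $99$ or $100$ syllables, according to whether or not $\nu(c)=1$ in $K$.

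Read cyclically, any six consecutive syllables of an entry or its inverse include three of the form $(z_j\,c\,z_{j+1})^{\pm1}$. These three determine the key, the orientation and the position. All syllables of a piece other than its first and last are complete syllables of the cyclic words in which it occurs. So a piece has at most $7$ syllables. As $7<99/12$, the symmetrized set of entries satisfies $C'(1/12)$.

By Greendlinger's lemma for free products \cite[Theorem V.9.3]{LS}, the normal form of any non-trivial element $g$ of the normal closure contains more than three quarters of the syllables of a cyclic conjugate of an entry or its inverse. In particular $g\notin K$. Discarding the syllables at the two ends, we find that $g$ contains a string $\sigma$ of $73$ complete syllables, where $\sigma\sigma'$ is a cyclic conjugate of $(\zeta(c)\nu(c)\inv)^{\pm1}$. At least $35$ syllables of $\sigma$ are $c^{\pm1}$. On the other hand, $\sigma'$ has at most $27$ syllables, each of length at most $\ell(c)$. So $\ell(c)$ is at most the word length of $g$, and replacing $\sigma$ by $\sigma'^{-1}$ strictly decreases that word length.

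Now treat $w$ as follows. Repeatedly replace subwords on a single $Y_i$ by geodesics on $Y_i$, and cancel inverse pairs of letters from $Z$, until the word is a geodesic in $K*F(Z)$. If it is not empty, find $\sigma$ as above and insert $(\sigma\sigma')\inv$ in front of it. This can be done by a free expansion followed by the insertion of an entry or its inverse, and it adds $O(n)$ letters. Then start again. The geodesic length drops each time, so there are at most $n$ rounds.
\end{proof}

Lemmas~\ref{steps}(1) and \ref{table} give the following.

\begin{cor}\label{criterion}
Suppose $Y$ is finite and $\PP$ is a presentation on $Y\cup Z$ whose relators hold in $K_\nu$. Suppose that, for all $k$, every basic word of length at most $k$ is trivial in $\PP$ and has $\Phi_\PP\le M(k)$. Then $\PP$ presents $K_\nu$, and $\Phi_\PP(n)\le M(Cn)+Cn$ for some constant $C$.
\end{cor}

\section{Passing to a finite presentation}\label{rope section}

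Here is the form in which we use the main theorem of \cite{BORS}.

\begin{thm}[Birget, Olshanskii, Rips \& Sapir]\label{bors}
A finitely generated group whose word problem is in \textup{NP} embeds, with linear distortion, in a finitely presented group with polynomially bounded Dehn function.
\end{thm}

Call a presentation $\langle X\mid R\rangle$ \emph{checkable} if $X$ is finite and the language $R$ is in NP. This says nothing about the word problem of its group, beyond its being recursively enumerable.

\begin{prop}\label{rope}
If $G$ has a checkable presentation $\PP=\langle X\mid R\rangle$, then $G$ embeds in a finitely presented group $\Gamma$ such that
\[
\Phi_\Gamma(n) \ \le \ q\bigl(n+\Phi_\PP(Cn)\bigr)
\]
for some polynomial $q$, some constant $C$, and each $\Phi\in\{\FL,\ID,\ED\}$.
\end{prop}

\subsection{The construction}\label{construction}

Choose any finite subset $R_0\subseteq R$. (It can be empty except in Section~\ref{doubling}.) Let $\hat X$ be a copy of $X$, and write $\hat r$ for the copy of a word $r$. Define a table over the free group $F(\hat X)*F(\mathcal A)$ by
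\[
\nu\nm r=\hat r \qquad (r\in R\smallsetminus R_0),
\]
and let $B$ be the resulting group. It is generated by $Y_B=\hat X\cup\mathcal A\cup Z$. (These copies of $\mathcal A$ and $Z$ are disjoint from $X$.)

By Lemma~\ref{table}, a word of length $n$ that is trivial in $B$ is freely equal to a product of at most $n$ conjugates of entries and their inverses, where the entries and the conjugators have length $O(n)$. This product, together with certificates that the relevant words $r$ lie in $R$, is a certificate of polynomial size. So the word problem of $B$ is in NP.

Theorem~\ref{bors} embeds $B$ with linear distortion in a group $E=\langle S\mid R_E\rangle$ that has a finite presentation and polynomially bounded Dehn function. We may assume $Y_B\subseteq S$.

For a word $b$ on $Y_B$, let $\pi(b)$ be the word on $X$ obtained by deleting the letters from $\mathcal A\cup Z$ and removing the hats. Then $\pi$ takes the entry $\zeta(\nm r)\hat r\inv$ to $r\inv$, so it induces a homomorphism $B\to G$. Define
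\begin{equation}\label{Gamma}
\Gamma \ := \ \bigl\langle\, S,X,s \ \bigm| \ R_E,\ R_0,\ \ [e,x]=1\ (e\in S,\,x\in X),\ \ s\inv ys=y\,\pi(y)\ (y\in Y_B)\,\bigr\rangle.
\end{equation}

\subsection{The estimate}

\begin{proof}[Proof of Proposition~\ref{rope}]
For any word $b$ on $Y_B$, the relations of \eqref{Gamma} give
\begin{equation}\label{pinch}
s\inv b\,s \ = \ b\,\pi(b)
\end{equation}
with area $O(\ell(b)^2)$. Take $b=\zeta(\nm r)\hat r\inv$, where $r\in R\smallsetminus R_0$. This word is trivial in $E$, with area polynomial in $\ell(r)$. So \eqref{pinch} shows that $r$ is trivial in $\Gamma$, with area polynomial in $\ell(r)$. By \eqref{FLA}, $\Phi_\Gamma(r)$ is polynomially bounded too.

It follows that $\Gamma$ is the HNN-extension of $E\times G$ along the isomorphism $(b,1)\mapsto(b,\pi(b))$, where $b\in B$. In particular $G$ embeds in $\Gamma$.

Next consider a word of length at most $m$ on $S\cup X$ that is trivial in $E\times G$. Use the commutators to separate its $S$-letters from its $X$-letters, which does not change its length. The resulting word on $S$ has polynomially bounded area. To the word on $X$ we apply Lemma~\ref{steps}(2). So, for some polynomial $q_0$,
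\begin{equation}\label{product}
\text{every such word has } \Phi_\Gamma\le q_0\bigl(m+\Phi_\PP(m)\bigr).
\end{equation}

Finally, let $w$ be any word of length $n$ that is trivial in $\Gamma$. We will remove its letters $s^{\pm1}$ in pairs, and must check that the word does not grow. Killing $X$ and $s$ defines a retraction $\rho:\Gamma\to E$. Choose $C_0\ge1$ so that any element of $B$ of length at most $k$ on $S$ has length at most $C_0k$ on $Y_B$.

At each stage, the current word will be obtained from $w$ by replacing some disjoint subwords $w'$ by words on $S\cup X$ that represent the same elements and have length at most $2C_0\ell(w')$. If any $s^{\pm1}$ remain, then by Britton's lemma the current word has a subword $s\inv cs$ with $c=(b,1)$ in $E\times G$, or a subword $scs\inv$ with $c=(b,\pi(b))$, for some $b\in B$. This subword came from a subword $w'$ of $w$, and $b=\rho(w')$. So $b$ is represented by a word on $Y_B$ of length at most $C_0\ell(w')$, which we also call $b$.

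Replace $c$ by $b$ in the first case and by $b\pi(b)$ in the second. Then use \eqref{pinch} to replace the whole subword by $b\pi(b)$ or $b$, respectively. The new word again has the required form. Eventually we reach a word on $S\cup X$ that is trivial in $E\times G$, and we delete it.

All the words in this process have length $O(n)$. Each discrepancy is either covered by \eqref{product} with $m=O(n)$, or has area $O(n^2)$ and so is covered by \eqref{FLA}. Lemma~\ref{steps}(1) completes the proof.
\end{proof}

\section{Doubling at the base point}\label{doubling}

This section proves Theorem~\ref{double}. It also gives the simplest example of the method of Section~\ref{computing}.

\subsection{A group with small diameter}

Let $h$ be one of the functions $m\mapsto m$ and $m\mapsto2^m$. Take the table over $K=F(\mathcal A)$ whose keys are the names of the integers $i\ge0$ and the names of the words $a^m$ on a single letter $a$, and whose values are all the empty word. Its entries are
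\[
W_i:=\zeta(\nm i) \quad\text{and}\quad V_m:=\zeta(\nm{a^m}),
\]
which have lengths $O(\log(i+2))$ and $O(m+1)$. Let $G=K_\nu$. Let $\P­P$ be the presentation on $\mathcal A\cup Z$ with relators
\[
W_0,\qquad W_{i+1}W_i^{-2}\quad(i\ge0),\qquad V_m\,W_{2^{h(m)}}\inv\quad(m\ge0).
\]
It is checkable, since each relator can be computed from its parameter in time polynomial in the length of the relator.

The word $W_i$ lies in the subgroup of the free group generated by $W_0$ and the $W_{j+1}W_j^{-2}$ with $j<i$. No conjugation is needed, so $\ID(W_i)=O(\ell(W_i))$. It follows that $\ID(V_m)=O(h(m)+1)$. By Corollary~\ref{criterion}, $\PP$ presents $G$ and $\ID_\PP(n)\le C\,h(Cn)$ for some $C$ and all $n\ge1$.

Let $\Gamma$ be the group \eqref{Gamma} for $\PP$, with $R_0=\{W_0\}$. By Proposition~\ref{rope},
\begin{equation}\label{upper}
\ID_\Gamma \text{ is polynomially bounded if } h(m)=m, \qquad \ID_\Gamma(n)\preceq2^n \text{ if } h(m)=2^m.
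\end{equation}

\subsection{Its area is large}

\begin{lemma}\label{lower}
In $\Gamma$, we have $\Area(V_m)\ge 2^{2^{h(m)}}$.
\end{lemma}

\begin{proof}
The words $W_i$ and $V_m$ are positive and are not proper powers. A piece of $\zeta(c)$, in the classical sense, contains no subword $z_jcz_{j+1}$. So its length is at most $2\ell(c)+2$, whereas $\zeta(c)$ has length $49\ell(c)+50$. The presentation of $G$ with relators all the $W_i$ and $V_m$ therefore satisfies $C'(1/6)$, and so is aspherical. Writing $G=F/N$, it follows that $N/[F,N]$ is free abelian with these relators as a basis \cite[III.10 and V.13]{LS}.

We may therefore assign any integers we like to these relators. We obtain a central extension $\tilde G$ of $G$ by an infinite cyclic group $\langle\xi\rangle$, together with lifts of the generators, such that
\[
W_i=\xi^{2^i} \quad\text{and}\quad V_m=W_{2^{h(m)}} \qquad\text{in }\tilde G.
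\]
Every relator of $\PP$ except $W_0$ holds in $\tilde G$. So the map $\pi$ of Section~\ref{construction} induces a homomorphism $\tilde\pi:B\to\tilde G$. Let $\tilde\Gamma$ be the HNN-extension of $E\times\tilde G$ along the isomorphism
\[
(b,\xi^k)\mapsto\bigl(b,\tilde\pi(b)\xi^k\bigr)\qquad(b\in B,\ k\in\Z).
\]
In $\tilde\Gamma$ the element $\xi$ is central and has infinite order. All the relators of \eqref{Gamma} hold there, except that $W_0=\xi$. So a product of $k$ conjugates of these relators and their inverses equals $\xi^j$ for some $j$ with $|j|\le k$. As $V_m$ equals $\xi$ to the power $2^{2^{h(m)}}$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{double}]
Since $\ell(V_m)=O(m+1)$, Lemma~\ref{lower} gives $\Area_\Gamma(n)\succeq2^{2^{h(n)}}$. By \eqref{exps}, $\FL_\Gamma(n)\succeq2^{h(n)}$ and $\ID_\Gamma(n)\succeq h(n)$. For $h(m)=m$, these bounds and \eqref{upper} give the second group. For $h(m)=2^m$, the upper bound \eqref{upper} and the inequalities \eqref{exps} match all three lower bounds, which gives the first group.
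\end{proof}

\section{Computing with small fillings}\label{computing}

We now embed a given group in one that has a checkable presentation with small filling function. Each of the three constructions has a \emph{test word} $\tau$ and uses a pair of relations
\[
\zeta(c)=1,\qquad \zeta(c\,\tau)=y,
\]
where $c$ is a name and $y$ is a word that we may want to kill. If $\tau$ is trivial, these force $y=1$. If $\tau$ is not trivial, then $c$ and $c\tau$ are different keys, and the relations are harmless entries in a table.

\subsection{Intrinsic diameter and time}

\begin{prop}\label{time}
Suppose the word problem of $G=\langle X\rangle$ is solvable in deterministic time $T(n)$, where $T$ is non-decreasing. Then $G$ embeds in a group with a checkable presentation $\PP$ for which $\ID_\PP(n)=O(n+\log T(Cn))$, for some $C$.
\end{prop}

\begin{proof}
\emph{The computation.} Take a deterministic one-tape Turing machine for the word problem. Arrange that it accepts by moving to cell $0$, writing a blank there, and staying there for ever in a special state. Its running time is at most a polynomial in $n+T(n)$.

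On input $w$, let $t(w,i,j)$ record the symbol in cell $j\in\Z$ at time $i\in\N$, together with the state if the head is at that cell. These records lie in a finite set. Identify it with a subset of a finite non-abelian simple group $A$, in such a way that the accepting record is the identity. Then $t(w,i,0)=1$ for some $i$ if and only if $w=1$ in $G$. There is a function $f:A^3\to A$ such that
\[
t(w,i+1,j) \ = \ f\bigl(t(w,i,j-1),\,t(w,i,j),\,t(w,i,j+1)\bigr).
\]
Maurer \& Rhodes \cite{MR} proved that every function $A^3\to A$ is given by a word in three variables and constants from $A$. Fix such a word for $f$. As $A$ is finite, we may assume that the variables occur only with positive exponents.

\emph{The table.} Let $K=G*A*F(\mathcal A)$. As generators of $A$ take all its non-trivial elements, so that each element of $A$ is written as one letter or as the empty word. For all words $w$ on $X$, all $i\in\N$ and $j\in\Z$, and all $\alpha\in A\smallsetminus\{1\}$, define
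\[
\nu\nm{w,i,j}=t(w,i,j),\qquad \nu\nm w=\text{the empty word},\qquad \nu(\nm w\,\alpha)=w.
\]
By Lemma~\ref{table}, $G$ embeds in $K_\nu$. Write $W(w,i,j):=\zeta(\nm{w,i,j})$.

\emph{The presentation.} Let $\PP$ have the generators of $K$ and $Z$, and the following relations for all $w,i,j,\alpha$ as above. (A relation $u=v$ stands for the relator $uv\inv$.)
\begin{enumerate}
\item[(a)] The multiplication table of $A$.
\item[(b)] $\zeta(\nm w)=1$ and $\zeta(\nm w\,\alpha)=w$.
\item[(c)] $W(w,0,j)=t(w,0,j)$.
\item[(d)] $W(w,i+1,j)=f\bigl(W(w,i,j-1),\,W(w,i,j),\,W(w,i,j+1)\bigr)$.
\item[(e)] $\zeta\bigl(\nm w\,W(w,i,0)\bigr)=w$.
\end{enumerate}
This presentation is checkable: guess the parameters and compute the relator. It does not involve running the machine.

Relations (a)--(d) clearly hold in $K_\nu$. So does (e). If $t(w,i,0)\ne1$ then it reduces to the second relation in (b). If $t(w,i,0)=1$ then $w=1$ in $G$, and it reduces to the first.

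\emph{Deriving the entries.} Fix $w,i,j$ and let $m=\ell\nm{w,i,j}$. We claim that
\begin{equation}\label{entry}
\ID_\PP\bigl(W(w,i,j)\,t(w,i,j)\inv\bigr) \ = \ O(m).
\end{equation}
Consider the pairs $(i',j')$ with $0\le i'\le i$ and $|j'-j|\le i-i'$. There may be exponentially many, but all the names $\nm{w,i',j'}$ have length $O(m)$. So the relators (a), and the relators (c) and (d) that have one of these $W(w,i',j')$ on the left, have length $O(m)$. Let $H$ be the subgroup of the free group generated by the conjugates $\alpha r\alpha\inv$, where $r$ is one of these relators and $\alpha\in A$. Every element of $H$ has $\ID=O(m)$.

Write $u\approx u'$ when $Hu=Hu'$. This equivalence relation is preserved by multiplication on the right. For $\alpha,\beta\in A$, write $[\alpha\beta]$ for their product in $A$, so that $\alpha\beta\approx[\alpha\beta]$ by (a). We show by induction on $i'$ that
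\begin{equation}\label{induct}
\alpha\,W(w,i',j') \ \approx \ [\alpha\,t(w,i',j')] \qquad\text{for \emph{all} }\alpha\in A.
\end{equation}
For $i'=0$ this follows from (c). For $i'>0$, relation (d) gives
\[
\alpha\,W(w,i',j') \ \approx \ \alpha\,g_1g_2\cdots g_k,
\]
where each $g_l$ is either a constant from $A$ or one of the three words $W(w,i'-1,\cdot)$. Absorb $g_1,g_2,\ldots,g_k$ into the leading element of $A$, one at a time from the left. This is justified by (a) when $g_l$ is a constant, and by the induction hypothesis otherwise. The result is $[\alpha\,t(w,i',j')]$, by the choice of the word $f$. This proves \eqref{induct}, and the case $\alpha=1$ gives \eqref{entry}. The remaining entries are the relators (b).

\emph{Deriving the relations of $G$.} Suppose $w=1$ in $G$. Then $t(w,i,0)=1$ for some $i$ such that $\nm{w,i,0}$ has length $m=O(1+\ell(w)+\log T(\ell(w)))$. Use (e) to replace $w$ by $\zeta(\nm w\,W(w,i,0))$. Delete the $49$ copies of $W(w,i,0)$ using \eqref{entry}, and then delete $\zeta(\nm w)$ using (b). By Lemma~\ref{steps}(1), $\ID_\PP(w)=O(m)$.

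Trivial words in $A$ and in $F(\mathcal A)$ have linear filling length. So we have dealt with all the basic words, and Corollary~\ref{criterion} completes the proof.
\end{proof}

\subsection{Filling length and space}

\begin{prop}\label{space}
If the word problem of $G=\langle X\rangle$ is in \textup{PSPACE}, then $G$ embeds in a group with a checkable presentation $\PP$ for which $\FL_\PP$ is polynomially bounded.
\end{prop}

\begin{proof}
Take a deterministic one-tape machine that solves the word problem in polynomial space. A \emph{configuration} $\kappa$ consists of a finite segment of tape with its contents, a position of the head in that segment, and a state. Let $\kappa^+$ be the next configuration on the same segment. If the machine has halted or would leave the segment, let $\kappa^+=\kappa$.

Let $A=\{1,\alpha\}$ be the group of order two. Define $t(\kappa,i)$ to be $1$ if $i$ applications of $\kappa\mapsto\kappa^+$ lead to an accepting configuration, and to be $\alpha$ otherwise. Define a table over $K=G*A*F(\mathcal A)$ by $\nu\nm{\kappa,i}=t(\kappa,i)$, with $\nu\nm w$ and $\nu(\nm w\,\alpha)$ as in the previous proof. Write $W(\kappa,i):=\zeta(\nm{\kappa,i})$. Let $\PP$ have the relations (a) and (b) from that proof, together with:
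\begin{enumerate}
\item[(c$'$)] $W(\kappa,0)=t(\kappa,0)$;
\item[(d$'$)] $W(\kappa,i+1)=W(\kappa^+,i)$;
\item[(e$'$)] $\zeta\bigl(\nm w\,W(\kappa,i)\bigr)=w$, whenever $\kappa$ is an initial configuration with input $w$, on a segment of any length.
\end{enumerate}
As before, $\PP$ is checkable and its relations hold in $K_\nu$.

Applying (d$'$) $i$ times and then (c$'$) converts $W(\kappa,i)$ to $t(\kappa,i)$ through words of length $O(\ell\nm{\kappa,i})$. So the entries have linear filling length. If $w=1$ in $G$, then $t(\kappa,i)=1$ for an initial configuration $\kappa$ of polynomial size and some $i$ with polynomially many binary digits. Using (e$'$) and (b) as in the previous proof, we find that $\FL_\PP(w)$ is polynomially bounded. Now apply Corollary~\ref{criterion}.
\end{proof}

\subsection{Extrinsic diameter and collapsing}

\begin{prop}\label{collapse}
Every finitely presented group $U=\langle X\mid R_U\rangle$ embeds in a group with a checkable presentation $\PP$ for which $\ED_\PP$ is polynomially bounded.
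\end{prop}

\begin{proof}
\emph{The table.} An \emph{index} is either a word on $X$ or an extra symbol $*$, which we regard as having length $0$. For each index $v$, take new letters $x_v$, one for each $x\in X$. For a word $u$ on $X$, write $u_v$ for its copy in these letters. Let $U_v$ be the group generated by the $x_v$ that is
\begin{itemize}
\item a copy of $U$, if $v=*$ or $v\ne1$ in $U$;
\item the trivial group, if $v=1$ in $U$.
\end{itemize}
Let $K$ be the free product of $F(\mathcal A)$ and all the $U_v$. For a word $v$ on $X$, the test word $v_v$ is trivial in $K$ if and only if $v=1$ in $U$.

A \emph{target} of a word $v$ is one of the letters $x_v$, or one of the words $v_{v'}$ where $v'$ is any index. If $v=1$ in $U$, then all its targets are trivial in $K$. Give each pair $(v,y)$, where $y$ is a target of $v$, a name $[v,y]$ which records $v$ and either $x$ or $v'$. These names are of a different kind from the names $\nm{v,x}$ below. Let $\bar v$ be a geodesic word equal to $v$ in $U$. Define a table by
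\begin{align*}
\nu\nm{v,x}&=x_v &&\text{for each index $v$ and each $x\in X$,}\\
\nu[v,y]&=\text{the empty word} &&\text{for each target $y$ of each word $v$,}\\
\nu\bigl([v,y]\,\bar v_v\bigr)&=y &&\text{for each target $y$ of each word $v$ with $v\ne1$ in $U$.}
\end{align*}
The group $K_\nu$ contains $U_*\cong U$. It is generated by the finite set $\mathcal A\cup Z$, because $x_v=\zeta(\nm{v,x})$. For any word $u$, let $u^\circ$ be the word on $\mathcal A\cup Z$ obtained by making these substitutions.

\emph{The presentation.} Let $\PP$ have generators $\mathcal A\cup Z$ and the relations
\begin{enumerate}
\item[(i)] $r_v^\circ=1$, for each $r\in R_U$ and each index $v$;
\item[(ii)] $\zeta([v,y])=1$, for each target $y$ of each word $v$;
\item[(iii)] $\zeta\bigl([v,y]\,v_v^\circ\bigr)=y^\circ$, for each target $y$ of each word $v$.
\end{enumerate}
This is checkable, as it makes no reference to which words are trivial in $U$. The relations hold in $K_\nu$. Indeed, (iii) comes from the table when $v\ne1$ in $U$, and reduces to (ii) when $v=1$ in $U$.

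\emph{Collapsing.} Suppose $v=1$ in $U$, say $v=\prod u_ir_i^{\pm1}u_i\inv$ in $F(X)$ with $r_i\in R_U$. Then
\begin{equation}\label{copy}
v_v^\circ \ = \ \prod\,(u_i)_v^\circ\;\bigl((r_i)_v^\circ\bigr)^{\pm1}\bigl((u_i)_v^\circ\bigr)\inv
\end{equation}
freely, so $v_v^\circ$ is trivial in the group of $\PP$ by (i). By (ii) and (iii), so is $y^\circ$ for every target $y$ of $v$. In particular, all the words $x_v^\circ$ are trivial in that group.

Now look again at \eqref{copy}. We have no control on the number of factors or on the lengths of the $u_i$. However, each $(u_i)_v^\circ$ is a concatenation of the words $(x_v^\circ)^{\pm1}$. These are trivial and have length $O(\ell(v)+1)$, so every prefix of $(u_i)_v^\circ$ represents an element within distance $O(\ell(v)+1)$ of the identity. The relators $(r_i)_v^\circ$ also have length $O(\ell(v)+1)$. Therefore $\ED_\PP(v_v^\circ)=O(\ell(v)+1)$.

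For a target $y$ of $v$, replace $y^\circ$ by the left side of (iii), delete the copies of $v_v^\circ$, and apply (ii). Lemma~\ref{steps}(1) gives
\begin{equation}\label{target}
\ED_\PP(y^\circ) \ = \ O\bigl(\ell([v,y])^2\bigr) \qquad\text{for every target $y$ of a word $v$ with $v=1$ in $U$.}
\end{equation}

\emph{General words.} Let $w$ be a word of length $n$ on $\mathcal A\cup Z$ that is trivial in $K_\nu$. Apply Lemma~\ref{table}, and then apply $u\mapsto u^\circ$ to every word in the process. The keys used have length at most $n$, so only letters $x_v$ with $\ell(v)\le n$ occur. Hence all the resulting words have length $O(n^2)$. It remains to bound $\ED_\PP(u^\circ)$ by a polynomial in $n$ for each basic word $u$ that arises. This is clear if $u$ is freely trivial.

Suppose $u=v_{v'}$ is trivial in a factor $U_{v'}$. If $U_{v'}$ is a copy of $U$, then $v=1$ in $U$ and $u$ is a target of $v$, so \eqref{target} applies. If $U_{v'}$ is trivial, then $v'=1$ in $U$ and each letter $x_{v'}$ is a target of $v'$. So we can delete the letters of $u$ one at a time using \eqref{target}.

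Suppose $u$ is an entry. If its key is $\nm{v,x}$, then $u^\circ$ is freely trivial. If its key is $[v,y]$, then $u^\circ$ is a relator (ii). If its key is $[v,y]\bar v_v$, then $u^\circ$ becomes a relator (iii) on replacing $49$ copies of $\bar v_v^\circ$ by $v_v^\circ$, and the previous paragraph covers those steps.

So $w$ is trivial in $\PP$, which shows that $\PP$ presents $K_\nu$. By Lemma~\ref{steps}(1), $\ED_\PP(w)$ is bounded by a polynomial in $n$.
\end{proof}

\section{Conclusion}\label{conclusion}

\begin{proof}[Proof of Theorem~\ref{main}]
The `only if' directions of (1) and (2), and the bound in terms of $T$ stated after the theorem, follow from Propositions~\ref{time} and \ref{space} combined with Proposition~\ref{rope}. For (3), embed $G$ in a finitely presented group by Higman's theorem \cite{Hig}, and then apply Propositions~\ref{collapse} and \ref{rope}.

For the `if' directions it is enough to treat the finitely presented overgroup $\langle X\mid R\rangle$, because each of the three properties passes to finitely generated subgroups. There is nothing to prove for (3). If $\FL$ is polynomially bounded, then the word problem is solvable nondeterministically in polynomial space, and so is in PSPACE by Savitch's theorem.

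Suppose $\ID$ is bounded by a polynomial $D$. A word of length $n$ is then trivial if and only if it lies in the subgroup of $F(X)$ generated by the words $uru\inv$ with $r\in R$ and $\ell(u)\le D(n)$. These generators have total length $2^{O(D(n))}$. Membership in a subgroup of a free group can be decided in time polynomial in the lengths of the word and of the generators, for instance by Stallings folding \cite{AM,Sta}. So the word problem is in EXPTIME.
\end{proof}

Here is the example with EXPTIME-complete word problem promised in the introduction. Let $\mathcal L$ be an EXPTIME-complete language of non-empty positive words on $\mathcal A$. Define a table over $F(\mathcal A)$, with all non-empty positive words as keys, by letting $\nu(c)$ be the empty word when $c\in\mathcal L$ and $\nu(c)=c$ otherwise. Then $\zeta(c)=1$ in $K_\nu$ if and only if $c\in\mathcal L$, so the word problem of $K_\nu$ is EXPTIME-hard. It is in EXPTIME because Lemma~\ref{table} reduces it to a search through the words of length $O(n)$. The overgroup provided by Theorem~\ref{main}(1) has polynomially bounded isodiametric function, and its word problem is EXPTIME-complete.

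\begin{proof}[Proof of Theorem~\ref{ext}]
Higman \cite{Hig} constructed a finitely presented group that contains every finitely presented group. Apply Theorem~\ref{main}(3) to it. The overgroup contains groups with unsolvable word problem, so its own word problem is unsolvable. A recursive bound on its isodiametric function would solve that word problem, by the algorithm in the proof of Theorem~\ref{main}.
\end{proof}

In Proposition~\ref{time} the diameter is linear in $n+\log T(Cn)$. The polynomial loss in the final theorem comes only from Proposition~\ref{rope}, and we do not know whether it can be avoided. In particular, we do not know whether every group whose word problem is solvable in time $2^{O(n)}$ embeds in a finitely presented group with linear isodiametric function.

\end{document}
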